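# Maxwell's count is sharp for random, pseudorandom and dense graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** A graph on $n>d$ vertices that is generically rigid in $\mathbb R^d$ has minimum degree at least $d$ and at least $dn-\binom{d+1}2$ edges. We prove that, for every $d=d(n)$, the random graph process becomes $d$-rigid at the very step at which these two conditions are met. We also prove that random $2d$-regular graphs are $d$-rigid for $d\ge2$, and that $(n,r,\lambda)$-graphs with $\lambda=o(r)$ are $(1/2-o(1))r$-rigid. This settles two conjectures and a question of Krivelevich, Lew and Michaeli. Finally, we show that the edge count alone decides the rigidity of every graph of minimum degree at least $(n+d)/2$.

## 1. Introduction

A graph $G=(V,E)$ on $n>d$ vertices is *$d$-rigid* if its rigidity matrix at a generic $\mathbf p:V\to\mathbb R^d$ has rank
$$M_d=dn-\binom{d+1}2 .$$
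Let $\operatorname{rig}(G)$ be the largest $d<n$ for which $G$ is $d$-rigid; all graphs are $0$-rigid. There are two obvious necessary conditions for $d$-rigidity: minimum degree $\delta(G)\ge d$, and Maxwell's count $e(G)\ge M_d$. No good combinatorial characterization is known for $d\ge3$. Much recent work asks whether the obvious conditions suffice for random, expanding and dense graphs.

### Random graphs

Let $(G_m)$ be the random graph process on $n$ vertices. We write *whp* for "with probability tending to 1".

**Theorem A.** *For every $1\le d=d(n)<n$, whp*
$$\min\{m: G_m\text{ is $d$-rigid}\}=\max\big\{M_d,\ \min\{m:\delta(G_m)\ge d\}\big\}.$$
*Moreover, for every $m=m(n)$, whp $\operatorname{rig}(G_m)=\min\{\delta(G_m),\ \max\{d<n:M_d\le m\}\}$.*

For fixed $d$ the first statement is due to Lew, Nevo, Peled and Raz [LNPR]; see also [JSS] for $d=2$. Krivelevich, Lew and Michaeli [KLM1] conjectured that $\operatorname{rig}(G(n,p))=(1+o(1))\,n(1-\sqrt{1-p})$ for $p=\omega(\log n/n)$. The best previous results were these.

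- Peled and Peleg [PP] proved the conjecture for $p=o(n^{-1/2})$. They also showed that $\operatorname{rig}=\delta$ for $p\le(\frac{2}{1-\log 2}-\varepsilon)\frac{\log n}n$.
- For larger $p$ the conjecture was known up to a constant factor [JLV, KLM3]. For instance, [JLV] gives $(7/32-o(1))n$ at $p=1/2$.

Theorem A proves the conjecture for all $p$ and removes the error term.

**Theorem B.** *Fix $c>0$. Let $4\le r=r(n)\le(1-c)n$ with $rn$ even, and let $d<n$ satisfy $M_d\le rn/2-2$. Then the uniformly random $r$-regular graph $G_{n,r}$ is whp $d$-rigid. In particular, this holds whenever $d\ge2$ and $r\ge 2d$.*

For fixed $d$ and $r$, the last statement is best possible and was conjectured in [KLM1]. It was known for $d=2$ [JSS] and for $r\ge501d$ [KLM3]. Peled [Pe] determined the rank up to an error $o(n)$. For growing $r$, rigidity in dimension $\Omega(r)$ was proved in [KLM4].

### Deterministic results

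An *$(n,r,\lambda)$-graph* is an $r$-regular graph on $n$ vertices whose nontrivial adjacency eigenvalues have absolute value at most $\lambda$.

**Theorem C.** *For every $\varepsilon>0$ there is $c>0$ such that every $(n,r,\lambda)$-graph with $\lambda\le cr$ is $d$-rigid for all*
$$d\le(1-\varepsilon)\,n\big(1-\sqrt{1-r/n}\big),$$
*and in particular for all $d\le(1-\varepsilon)r/2$.*

By Maxwell's count this is asymptotically optimal at every density. The previous bound was $\lfloor10^{-6}r\rfloor$, proved in [KLM4]. That paper asks whether $(1/2-o(1))r$ is the truth.

**Theorem D.** *If $\delta(G)\ge(n+d)/2$, then the generic $d$-dimensional rigidity matrix of $G$ has rank $\min\{e(G),M_d\}$. Thus $G$ is $d$-rigid if and only if $e(G)\ge M_d$.*

Two equal cliques sharing $d-1$ vertices show that $(n+d-3)/2$ does not suffice. It was conjectured in [KLM2] that
$$\delta(G)\ge\max\Big\{\frac{n+d}2-1,\ 2d-\frac{d(d+1)}n\Big\}$$
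implies $d$-rigidity. Jordán, Liu and Villányi [JLV] proved this for $d\le n/29$, and showed that $\delta\ge n/2+d-1$ always suffices. Haslegrave, Michaeli and Nixon [HMN] treated graphs with $\delta\ge n-3$ whose complement has no $C_3$ or $C_4$ component.

For $d>n/2$, the second term of the maximum forces $G$ to be complete or to have $\delta\ge(n+d)/2$. So Theorem D proves the conjecture for all $d>n/2$. For $n/29<d\le n/2$ we fall short of it by at most 1 in the degree.

**Theorem E.** *Fix $d\ge2$.*

*(a) For all $\Delta$ and $\eta>0$, every graph of sufficiently large girth with maximum degree at most $\Delta$, in which each vertex set $U$ spans at most $(d-\eta)|U|$ edges, is independent in the generic $d$-dimensional rigidity matroid.*

*(b) For each $r\ge2d+1$, every connected vertex-transitive $r$-regular graph of sufficiently large girth is $d$-rigid.*

For regular graphs of large girth, the rank was previously known up to an error $o(n)$ [Pe].

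### Method

The main step is deterministic. In a pseudorandom graph at the Maxwell threshold, every circuit of the rigidity matroid contains almost all the edges (Theorem 4.1 and Proposition 6.2). For growing degree, we prove this by comparing the stresses lost when a vertex is deleted with the stresses gained when the dimension is lowered. Theorems A and B then follow by resampling one or two edges. Theorem D is a separate dimension count.

Several ideas come from earlier work.

- Kernels of stress matrices were studied in [Co, GHT].
- The passage from a dense closure to rigidity follows [LNPR, PP].
- Counting along a random vertex order follows Villányi [Vi].
- The varieties in Section 3 are the orthogonal representations of [LSS].
- The trace bound in Lemma 4.2 is in the spirit of [BDWY], and Lemma 5.1 is in the spirit of the results on generic hyperplane sections in [Gr].
- Lemma 6.1 is a variant of Peled's rank estimate [Pe], proved with Lück's determinant argument [Lü].

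### Notation and standard facts

We write $N[v]=N(v)\cup\{v\}$. The number of edges inside $U$ is $e(U)$, and $e(U,W)$ counts adjacent ordered pairs in $U\times W$. For $Y\subseteq V$, $\mathbb R^Y$ is the space of vectors supported on $Y$. We write $t_+=\max(t,0)$.

Rank and closure in the generic $d$-dimensional rigidity matroid are denoted by $\operatorname{rk}_d$ and $\operatorname{cl}_d$. A $d$-circuit has minimum degree at least $d+1$, and $\operatorname{cl}_{d+1}(G)\subseteq\operatorname{cl}_d(G)$. Adding a vertex of degree at least $d$ preserves $d$-rigidity [GSS], which gives the following.

**Absorption.** *If $Q$ is a clique of $\operatorname{cl}_d(G)$, and every nonempty $B\subseteq V\setminus Q$ contains a vertex with at least $d$ neighbours outside $B$, then $G$ is $d$-rigid.*

In asymptotic arguments we pass to subsequences freely.

## 2. Stress spaces

Fix $x_0,x_1,\ldots\in\mathbb R^V$ with algebraically independent entries, and put $P_k=\operatorname{span}(x_0,\dots,x_k)$. Let $S_k(G)$ be the space of symmetric $V\times V$ matrices $\Omega$ such that $\Omega P_k=0$ and $\Omega_{uv}=0$ for distinct nonadjacent $u,v$.

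The configuration $\mathbf p(u)=(x_1(u),\dots,x_k(u))/x_0(u)$ is generic. The map $\Omega\mapsto(x_0(u)\Omega_{uv}x_0(v))_{uv\in E}$ identifies $S_k(G)$ with the row dependencies of its rigidity matrix. Hence
$$\sigma_k(G):=\dim S_k(G)=e(G)-\operatorname{rk}_k(G).$$
Define
$$\Lambda_k(v)=\{\Omega e_v:\Omega\in S_k\}\subseteq\mathbb R^{N[v]}\cap P_k^\perp,\qquad \ell_k(v)=\dim\Lambda_k(v),\qquad Z_k=\sum_v\Lambda_k(v).$$
The dimensions of these spaces do not depend on the generic choice of the $x_i$.

**Lemma 2.1.** *Let $k\ge1$.*

*(a) $\ell_k(v)=\sigma_k(G)-\sigma_k(G-v)\le(\deg v-k)_+$.*

*(b) $\dim Z_k\le\sigma_{k-1}-\sigma_k\le(n-k)_+$.*

*(c) If $\ell_k(v)>0$, then $\ell_{k-1}(v)>\ell_k(v)$.*

*(d) If $q$ is an infinitesimal motion of $(G,\mathbf p)$ in $\mathbb R^k$, then the function $u\mapsto x_0(u)\langle q(u),\mathbf p(u)\rangle$ and the coordinates of $u\mapsto x_0(u)q(u)$ lie in $Z_k^\perp$.*

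*Proof.* (a) The kernel of $\Omega\mapsto\Omega e_v$ is $S_k(G-v)$, and $\mathbb R^{N[v]}\cap P_k^\perp$ has dimension $(\deg v-k)_+$.

(c) We have $\Lambda_k(v)\subseteq\Lambda_{k-1}(v)\cap x_k^\perp$. The nonzero space $\Lambda_{k-1}(v)$ is defined over the field generated by $x_0,\dots,x_{k-1}$, so it is not orthogonal to $x_k$.

For (b) and (d) we use a standard observation. If linear maps $T_y$ depend linearly on $y$, and $T_x$ has maximal rank among them, then
$$T_y(\ker T_x)\subseteq\operatorname{im}T_x\quad\text{for all }y. \tag{2.1}$$
Otherwise $T_{x+ty}$ would have larger rank for small $t\neq0$.

(b) Let $T_y:S_{k-1}\to\mathbb R^V$ be $\Omega\mapsto\Omega y$. The map $T_{x_k}$ has maximal rank and kernel $S_k$. Its image has dimension $\sigma_{k-1}-\sigma_k$ and lies in $P_{k-1}^\perp$. By (2.1), this image contains $Z_k$.

(d) Let $T_y(\Omega)=\Omega y$, where now $y\in\mathbb R^{V\times(k+1)}$ and $\Omega$ ranges over all symmetric matrices supported on the edges and the diagonal. Put $x=(x_0,\dots,x_k)$, and let $\Xi$ have rows $x_0(u)\big(-\langle q(u),\mathbf p(u)\rangle,\,q(u)\big)$. The $uw$ entry of $\Xi x^T+x\Xi^T$ is
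$$-x_0(u)x_0(w)\langle q(u)-q(w),\mathbf p(u)-\mathbf p(w)\rangle .$$
This vanishes on the edges and the diagonal, so $\Xi\perp\operatorname{im}T_x$. By (2.1), $\Xi\perp\Omega y$ for all $\Omega\in S_k$ and all $y$. That is, $\Omega\Xi=0$. ∎

For $k<n$, let $D_k(G)=M_k-\operatorname{rk}_k(G)$ be the number of degrees of freedom. Parts (a) and (b) give
$$0\le D_{k-1}(G)\le D_k(G),\qquad D_k(G-v)-D_k(G)=\deg v-k-\ell_k(v). \tag{2.2}$$

## 3. Proof of Theorem D

Let $F$ be the complement of $G$, and write $F(v)$ for the neighbourhood of $v$ in $F$. Put $s=n-d-1$ and $L=(s+1)/2$. The hypothesis says that $|F(v)|+1\le L$ for all $v$; in particular $s\ge1$.

The complex symmetric $s\times s$ matrices of rank $\rho$ form a variety of dimension
$$m_\rho=\rho s-\binom\rho2=\sum_{i=1}^s\min(i,\rho).$$
Note that $m_s=\binom n2-M_d$.

**Lemma 3.1.** *For $0\le\rho\le s$, the variety*
$$W_\rho=\{z\in(\mathbb C^\rho)^V: z_u^Tz_v=0\text{ for all }uv\in F\}$$
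*has codimension at least $e(F)\,m_\rho/m_s$.*

*Proof.* Split $W_\rho$ into finitely many constructible pieces according to the function $y(X)=\dim\operatorname{span}(z_u:u\in X)$, $X\subseteq V$. Fix one piece, and put $\alpha=\rho/2$.

Order $V$, and let $T_u$ be the set of vertices before $u$. Given the earlier vectors, $z_u$ is constrained in two ways.

- It is orthogonal to a subspace of dimension $a_u=y(F(u)\cap T_u)$.
- For $v\in F(u)$, put $b_{uv}=y(F(v)\cap T_u)$. Call $(u,v)$ *dependent* if adding $u$ to $F(v)\cap T_u$ does not increase $y$. In that case $z_u$ lies in a known subspace of dimension $b_{uv}$.

So the piece has codimension at least $\sum_uc_u$, where $c_u$ is the maximum of $a_u$ and the numbers $\rho-b_{uv}$ over dependent pairs $(u,v)$. Since $\rho-b_{uv}=\alpha+(\alpha-b_{uv})$ and $|F(u)|\le L$,
$$c_u\ge\min(a_u,\alpha)+\frac1L\sum_{v:\,(u,v)\text{ dependent}}(\alpha-b_{uv})_+ .$$
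Choose the order uniformly at random. Charge the first term to $u$, and the summand indexed by $v$ to $v$.

Fix $v$ with $k=|F(v)|\ge1$, and condition on the relative order of $F(v)$. Let $y_j$ be the value of $y$ on the first $j$ elements of $F(v)$. The vertex $v$ is equally likely to fall into each of the $k+1$ gaps. Its expected charge is therefore $\sum_{j=1}^k\tau_j$, where
$$\tau_j=\frac{\min(y_j,\alpha)}{k+1}+\mathbf 1[y_j=y_{j-1}]\,\frac{(\alpha-y_j)_+}{L}.$$
At the indices with $y_{j-1}<y_j\le\alpha$, the values of $\tau_j$ are $\frac1{k+1},\frac2{k+1},\dots$ in turn. At every other index $\tau_j\ge\alpha/L$, because $k+1\le L$. Hence the expected charge is at least
$$\sum_{i=1}^k\phi\Big(\frac i{k+1}\Big),\qquad\text{where }\ \phi(t)=\min\Big(t,\frac\rho{s+1}\Big).$$

For concave $\phi$, the average $\frac1k\sum_{i=1}^k\phi(\frac i{k+1})$ is nonincreasing in $k$ [BJ]. To see this, apply concavity to
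$$\frac i{k+1}=\frac{k+1-i}{k+1}\cdot\frac i{k+2}+\frac i{k+1}\cdot\frac{i+1}{k+2}$$
and sum over $i$. As $k\le s$, the expected charge of $v$ is at least
$$\frac ks\sum_{i=1}^s\phi\Big(\frac i{s+1}\Big)=\frac{k\,m_\rho}{2m_s}.$$
Summing over $v$ proves the lemma. ∎

Consider the variety of pairs $(B,g)$, where $B$ is a complex symmetric $s\times s$ matrix, $g\in\mathbb C^{V\times s}$ has rows $g_u^T$, and $g_u^TBg_v=0$ for all $uv\in F$.

If $g$ has rank $s$, then $B\mapsto gBg^T$ identifies the fibre over $g$ with the space $S_d(G)$ formed from $d+1$ vectors spanning $\ker g^T$. By semicontinuity, this fibre has dimension at least $\sigma_d(G)$. So the variety has dimension at least $ns+\sigma_d(G)$.

On the other hand, the part where $B$ has rank $\rho$ has dimension $m_\rho+n(s-\rho)+\dim W_\rho$. Lemma 3.1 now gives
$$\sigma_d(G)\le\max_\rho\, m_\rho\Big(1-\frac{e(F)}{m_s}\Big)=(m_s-e(F))_+=(e(G)-M_d)_+ .$$
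Thus $\operatorname{rk}_d(G)\ge\min\{e(G),M_d\}$, and the reverse inequality always holds. This proves Theorem D. ∎

**Corollary 3.2.** *Fix $c>0$. If $d\le(1-c)n$ and $\operatorname{cl}_d(G)$ misses only $o(n^2)$ pairs, then $\operatorname{cl}_d(G)$ has a clique on $n-o(n)$ vertices.*

*Proof.* Delete $o(n)$ vertices so that the rest of the closure has minimum degree $n-o(n)$. This graph is $d$-rigid by Theorem D. It is also closed, so it is complete. ∎

## 4. Circuits in pseudorandom graphs

Consider a sequence of graphs $G$ with $n\to\infty$ vertices, average degree $r>0$, maximum degree $\Delta$ and adjacency matrix $A$. For $\theta\in[0,1)$, call the sequence *$\theta$-pseudorandom* if
$$r/n\to\theta,\qquad\Delta=O(r),\qquad\lambda:=\|A-\tfrac rnJ\|=o(r),$$
where $J$ is the all-ones matrix. Then $r\to\infty$, and for all $U,W\subseteq V$,
$$\sum_u\Big(|N(u)\cap W|-\frac rn|W|\Big)^2\le\lambda^2|W|,\qquad\Big|e(U,W)-\frac rn|U||W|\Big|\le\lambda\sqrt{|U||W|}. \tag{4.1}$$
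For fixed $t>0$, induced subgraphs on $(t+o(1))n$ vertices are again $\theta$-pseudorandom, with average degree $(t+o(1))r$.

Put $\kappa_*=1/(1+\sqrt{1-\theta})<1$, so that $2\kappa_*=1+\theta\kappa_*^2$. For $d<n$, we have $M_d=(1+o(1))e(G)$ exactly when $d=(\kappa_*+o(1))r$.

**Theorem 4.1.** *Let $G$ be $\theta$-pseudorandom and $d=(\kappa_*+o(1))r$. Then every $d$-circuit in $G$ has $(1-o(1))e(G)$ edges. Consequently $D_k(G)=o(nr)$ for all $k\le\kappa_*r$.*

We need two lemmas.

**Lemma 4.2.** *For $\theta\in[0,1)$ and $\eta\in(0,1)$ there is $\kappa=\kappa(\theta,\eta)\in(0,\kappa_*)$ with the following property. Let $G$ be $\theta$-pseudorandom, let $H$ be a spanning subgraph with $e(H)\le(1-\eta)e(G)$, and let $k=(\kappa+o(1))r$. Then, in $H$,*
$$\sum_v\ell_k(v)\le\kappa r\dim Z_k+o(nr).$$

*Proof.* Let $P\subseteq\mathbb R^V$ be any subspace of dimension at most $k$. Let generic tuples $(x_0,\dots,x_k)$ converge to a tuple spanning $P$, and take limits of $Z_k$ and the $\Lambda_k(v)$ in the Grassmannians. This gives a subspace $Z\subseteq P^\perp$ with
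$$\dim Z=\dim Z_k,\qquad\dim(Z\cap\mathbb R^{N_H(v)})\ge\ell_k(v)-1\quad\text{for all }v.$$
It therefore suffices to find one $P$ such that
$$\sum_v\dim(Z\cap\mathbb R^{N_H(v)})\le\kappa r\dim Z+o(nr)\quad\text{for all subspaces }Z\subseteq P^\perp. \tag{4.2}$$

**Case $\theta=0$.** Take $\kappa=1/(2+\eta)$, and let $P$ be spanned by $k$ independent standard Gaussian vectors. Put $h_v=\deg_Hv$ and $w_v=(1-k/h_v)_+$, with $w_v=0$ if $h_v=0$. Let $\Pi_v$ be the orthogonal projection onto $P^\perp\cap\mathbb R^{N_H(v)}$.

If $h_v\le k$, then almost surely $\Pi_v=0$. Otherwise $\Pi_v$ is a uniformly random projection of rank $h_v-k$ in $\mathbb R^{N_H(v)}$, and its mean is $w_v$ times the identity of that space. Each entry has variance at most $1/k$. Off the diagonal this follows from symmetry and $\|\Pi_v\|_F^2\le h_v$. The diagonal entries are Beta variables of variance at most $1/h_v$.

Put $B=\sum_v\Pi_v$. The entry $B_{uu'}$ is a sum of at most $(A^2)_{uu'}$ such entries, so
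$$\mathbb E\|B-\mathbb EB\|_F^2\le\frac{\operatorname{tr}A^4}k\le\frac{(r+\lambda)^4+\lambda^2nr}k=o(nr^2).$$
Fix $P$ with $\|B-\mathbb EB\|_F=o(\sqrt n\,r)$. The matrix $\mathbb EB$ is diagonal, with entries at most those of the vector $Aw$. Also $\|Aw-r\bar w\mathbf 1\|\le\lambda\sqrt n$, where $\bar w$ is the average of the $w_v$. If $\Pi_Z$ is the projection onto $Z$, then
$$\sum_v\dim(Z\cap\mathbb R^{N_H(v)})\le\operatorname{tr}(\Pi_ZB)\le r\bar w\dim Z+o(nr).$$
For $t>0$ and $0\le a\le1/2$ we have $(1-a/t)_+\le1-2a+at$. Taking $a=k/r$ and $t=h_v/r$ gives
$$\bar w\le1-2\kappa+\kappa(1-\eta)+o(1)=\kappa+o(1).$$
This proves (4.2).

**Case $\theta>0$.** Define $\kappa\in(0,\kappa_*)$ by $(1-\eta)(1-\kappa)^2=(1-\theta)\kappa^2$. Put $\gamma=\kappa\theta=\lim k/n$ and $\mu=(1-\eta)(\theta-\gamma)$. Then $(\theta-\gamma)\mu=(1-\theta)\gamma^2$. Considering $\zeta\ge\mu/\gamma$ and $\zeta\le\mu/\gamma$ separately, we get
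$$\min\{\mu,\ (\theta\zeta-(1-\theta)\gamma)_+\}\le\gamma\zeta\qquad(\zeta\ge0). \tag{4.3}$$

Fix a large integer $b$. Partition $V$ at random into blocks of size $b$ and a remainder of fewer than $b$ vertices. Some such partition has the following two properties.

(i) For all but $o(n)$ blocks $X$, the law of $N_G(v)\cap X$, for uniform $v\in V$, is within $o(1)$ of the law of a $\theta$-random subset of $X$.

(ii) The average over blocks of $\xi_X=\frac1n\sum_v\big||N_H(v)\cap X|-\frac bn\deg_Hv\big|$ is at most $2\sqrt b$.

For (i), expose the vertices of a block one at a time, and apply (4.1) to the cells of the Venn diagram of the neighbourhoods already exposed. For (ii), the hypergeometric variance gives $\mathbb E\xi_X\le\sqrt b$. Markov's inequality then gives both properties at once.

Let $a=\lfloor\gamma b\rfloor-1$. In each block choose a generic $a$-dimensional subspace $P_X\subseteq\mathbb R^X$, and put $P=\bigoplus P_X$. Then $\dim P\le k$ for large $n$.

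Order the parts of the partition. Given $Z\subseteq P^\perp$, let $Z_X$ consist of the restrictions to $X$ of those vectors of $Z$ that vanish on all earlier parts. Put $\nu_X(N)=\dim(Z_X\cap\mathbb R^{N\cap X})$. Then
$$Z_X\perp P_X,\qquad\sum_X\dim Z_X=\dim Z,\qquad\dim(Z\cap\mathbb R^N)\le\sum_X\nu_X(N).$$
The remainder contributes at most $bn$ to (4.2). For a block $X$, write $z=\dim Z_X$ and $\bar\nu_X=\frac1n\sum_v\nu_X(N_H(v))$. We bound $\bar\nu_X$ in two ways.

First, $\nu_X(N)\le(|N\cap X|-a)_+$, since $P_X$ is generic. All but $o(n)$ vertices have degree at most $(\theta+o(1))n$, and $(t-\gamma)_+\le t(\theta-\gamma)/\theta$ for $t\in[0,\theta]$. Hence
$$\bar\nu_X\le\mu b+\xi_X+O(1). \tag{4.4}$$

Second, let $N$ be a $\theta$-random subset of $X$. Reveal membership in $N$ one element at a time, and keep track of the subspace of $Z_X$ that vanishes on the elements found to be absent. Suppose that $j$ elements have been found absent and that this subspace has dimension $z-j>0$. Its support has size at least $z-j+a$. So, if fewer than $z+a$ elements have been revealed, the support contains an unrevealed element. Reveal that one next; if it is absent, the dimension drops by one. It follows that
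$$\mathbb E\,\nu_X(N)\le\mathbb E\big(z-\operatorname{Bin}(z+a,1-\theta)\big)_+\le(\theta z-(1-\theta)a)_++\sqrt b .$$
Since $N_H(v)\subseteq N_G(v)$, every block as in (i) satisfies
$$\bar\nu_X\le(\theta z-(1-\theta)\gamma b)_++O(\sqrt b). \tag{4.5}$$

By (4.3)–(4.5), these blocks have $\bar\nu_X\le\gamma z+\xi_X+O(\sqrt b)$. Summing over blocks bounds the left side of (4.2) by $\gamma n\dim Z+O(n^2/\sqrt b)+o(n^2)$. Letting $b\to\infty$ slowly completes the proof. ∎

**Lemma 4.3.** *Let $G$ and $H$ be as in Lemma 4.2, let $\kappa=\kappa(\theta,\eta/2)$, and put $d_0=\lceil\kappa r\rceil$. Then $\sigma_{d_0}(H)=o(nr)$.*

*Proof.* Let $T$ contain each vertex independently with probability $t$. Put $f_k(t)=\mathbb E\,\sigma_k(H[T])$, with $f_k=f_0$ for $k<0$. Then $f_{k-1}\ge f_k$ and $f_k(0)=0$. Differentiating and using Lemma 2.1(a),
$$tf_k'(t)=\mathbb E\sum_{v\in T}\ell_k^{H[T]}(v)\quad(k\ge1),\qquad 0\le f_k'\le nr\quad(\text{all }k).$$

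Fix $t>0$. By Chebyshev's inequality, whp $|T|=(t+o(1))n$ and $e(H[T])\le(1-\eta/2)e(G[T])$. Lemma 4.2 applies to every sequence of such sets $T$, so its error term is uniform over them. Combining it with Lemma 2.1(b) gives
$$f_k'(t)\le\kappa r\,\big(f_{k-1}(t)-f_k(t)\big)+o(nr)\qquad\text{uniformly for }|k-t\kappa r|\le r^{2/3}. \tag{4.6}$$

Now make the dimension random as well. Let $K=d_0-\operatorname{Poisson}((1-t)\kappa r)$ and $\varphi(t)=\mathbb Ef_K(t)$. Then $\varphi(0)=0$, $\varphi(1)=\sigma_{d_0}(H)$, and
$$\varphi'(t)=\mathbb E\big[f_K'(t)-\kappa r\,(f_{K-1}(t)-f_K(t))\big]\le nr .$$
Whp $|K-t\kappa r|\le r^{2/3}$. So (4.6) gives $\limsup_n\varphi'(t)/(nr)\le0$ for each $t\in(0,1)$. By Fatou's lemma, $\varphi(1)=o(nr)$. ∎

*Proof of Theorem 4.1.* Suppose that a $d$-circuit $C$ has at most $(1-\eta)e(G)$ edges, for a fixed $\eta>0$. Let $H=(V,E(C))$, take $d_0$ from Lemma 4.3, and put $j=\lfloor(d-d_0)/2\rfloor=\Omega(r)$.

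Since $C$ has minimum degree greater than $d$, (4.1) gives $|V(C)|\ge(d-\lambda)n/r=\Omega(n)$. Each $v\in V(C)$ has $\ell_d(v)\ge1$ in $H$. By Lemma 2.1(c), $\ell_k(v)\ge j$ for $d_0<k\le d_0+j$.

The dimension of a subspace of $\mathbb R^V$ is its number of pivot positions in echelon form. The pivots of $\Lambda_k(v)$ lie in $N[v]$ and are pivots of $Z_k$. Hence, for these $k$,
$$\dim Z_k\ge\frac1{\Delta+1}\sum_v\ell_k(v)=\Omega(n).$$
Summing Lemma 2.1(b) over these $k$ gives $\sigma_{d_0}(H)=\Omega(nr)$. This contradicts Lemma 4.3.

It follows that $\operatorname{rk}_d(G)=(1-o(1))e(G)$, so $D_d(G)=o(nr)$. Taking $d=\lceil\kappa_*r\rceil$ and using (2.2) gives the last assertion. ∎

## 5. Proof of Theorem C

We must pass from $o(nr)$ degrees of freedom to none. The first step describes the case of least possible growth in Lemma 2.1(c).

**Lemma 5.1.** *If $\ell_k(v)=\ell_{k+1}(v)+1\ge2$, then $\Lambda_k(v)=\mathbb R^Y\cap P_k^\perp$ for some $Y\subseteq N[v]$.*

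*Proof.* Work over $\mathbb C$, with $\perp$ referring to the standard bilinear form, and let $x=(x_0,\dots,x_k)$ vary. On the Zariski open set where $\dim S_k(G)$ and $\dim S_k(G-v)$ are minimal, the spaces $\Lambda_k(v)$ form a vector bundle. Let $I_k$ be the closure of the set of pairs $(z,x)$ with $x$ in this open set and $z\in\Lambda_k(v)$.

The variety $I_k$ is irreducible of dimension $(k+1)n+\ell_k(v)$, and its fibre over a generic $x$ is $\Lambda_k(v)$. It is invariant under permutations of the $x_i$. It is also invariant under $(z,x)\mapsto(\Gamma z,\Gamma^{-1}x)$ for invertible diagonal $\Gamma$, as one sees from $\Omega\mapsto\Gamma\Omega\Gamma$. Forgetting any one of the $k+2$ vectors $x_i$ maps $I_{k+1}$ into $I_k$.

The set
$$I'=\{(z,x,y):(z,x)\in I_k,\ z\ne0,\ y\perp z\}$$
is irreducible of dimension $(k+2)n+\ell_k(v)-1=\dim I_{k+1}$. It contains a dense open subset of $I_{k+1}$. Hence $I'\subseteq I_{k+1}$.

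So if $(z,x)\in I_k$ and $z\ne0$, we may replace any $x_i$ by any vector of $z^\perp$ and remain in $I_k$. Repeating this, we get $(z,x')\in I_k$ for every tuple $x'$ of vectors in $z^\perp$.

Return to our generic $x$, and choose $z\in\Lambda_k(v)$ with maximal support $Y$. Then $\Lambda_k(v)\subseteq\mathbb R^Y\cap P_k^\perp$. Let $z'\in P_k^\perp$ have support exactly $Y$, and write $z'=\Gamma z$ with $\Gamma$ invertible and diagonal. Each $\Gamma x_i$ is orthogonal to $z$, so $(z,\Gamma x)\in I_k$. Therefore $(z',x)\in I_k$, that is, $z'\in\Lambda_k(v)$. Such vectors $z'$ are dense in $\mathbb R^Y\cap P_k^\perp$. ∎

Write $\hat x_u=(x_0(u),\dots,x_k(u))$. Call a function $f$ *linear on $Y$* if there is $a\in\mathbb R^{k+1}$ with $f(u)=\langle a,\hat x_u\rangle$ for all $u\in Y$. The coefficient vector $a$ is unique when $|Y|\ge k+1$. In the situation of Lemma 5.1, every $f\in Z_k^\perp$ is linear on $Y$.

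**Lemma 5.2.** *Let $(Y_i)$ be subsets of a nonempty set $U\subseteq V$, each of size at least $y\ge k+1$. Let $\mathcal F$ be the space of functions on $U$ that are linear on every $Y_i$, with coefficient maps $a_i:\mathcal F\to\mathbb R^{k+1}$. Suppose that every $u\in U$ lies in two sets $Y_i,Y_j$ with $a_i\ne a_j$. Then*
$$y\le\frac{2(k+1)}{1+(k+1)/|U|}.$$

*Proof.* For $T\subseteq U$, let $\mathcal F(T)$ be the space of functions on $T$ that are linear on every $Y_i\cap T$. Add the elements of $U$ in random order. Consider the step that adds $u$ to $T$, and let $Y_i,Y_j$ be two sets chosen in advance for $u$ as in the hypothesis. Let $E_i$ be the event $|Y_i\cap T|\ge k+1$. It has probability $1-(k+1)/|Y_i|$. Define $E_j$ similarly.

The restriction map $\mathcal F(T\cup\{u\})\to\mathcal F(T)$ has kernel of dimension at most one. It is injective if $E_i$ or $E_j$ holds.

If both events hold, then $a_i-a_j$ is a well-defined nonzero map on $\mathcal F(T)$, defined over the field generated by the $\hat x_w$ with $w\in T$. Since $\hat x_u$ is generic over this field, the functional $f\mapsto\langle a_i(f)-a_j(f),\hat x_u\rangle$ is nonzero. It vanishes on the image of the restriction map, so that map is not onto.

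In all cases the dimension increases by at most $1-\mathbf 1_{E_i}-\mathbf 1_{E_j}$. Taking expectations,
$$k+1\le\dim\mathcal F\le|U|\Big(\frac{2(k+1)}y-1\Big),$$
which is the claim. ∎

**Lemma 5.3.** *If every $f\in Z_k^\perp$ is linear on $Q$, then the vertices of $Q$ with at least $k+1$ neighbours in $Q$ form a clique of $\operatorname{cl}_k(G)$.*

*Proof.* Let $w$ be such a vertex and $q$ an infinitesimal motion. By Lemma 2.1(d) and $P_k\subseteq Z_k^\perp$, the function $u\mapsto x_0(u)\langle q(u)-q(w),\mathbf p(u)-\mathbf p(w)\rangle$ lies in $Z_k^\perp$. It is linear on $Q$ and vanishes at $k+1$ points of $Q$. So it vanishes on $Q$. ∎

*Proof of Theorem C.* Take a sequence of counterexamples with $\lambda/r\to0$ and $r/n\to\theta$. If $\theta=1$, Theorem D gives a contradiction. So assume that the sequence is $\theta$-pseudorandom. It suffices to show, for each fixed $\varepsilon\in(0,1/2)$, that $G$ is eventually $k$-rigid for some $k\ge(1-2\varepsilon)\kappa_*r$. Put $d'=\lfloor(1-\varepsilon)\kappa_*r\rfloor$.

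**Step 1: deleting a few vertices.** Fix $\beta\in(0,\varepsilon)$. Repeatedly delete a vertex with $\deg v-d'-\ell_{d'}(v)>\beta r$ in the current graph. After $\lceil\beta n\rceil$ deletions, (2.2) would give $D_{d'}\ge\beta^2nr$. This contradicts Theorem 4.1 for the remaining graph, so the process stops earlier.

Letting $\beta\to0$ slowly, we obtain an induced subgraph $G'$ on $n-o(n)$ vertices in which all but $o(n)$ vertices satisfy
$$\ell_{d'}(v)+d'\ge r-o(r).$$
From now on, $\ell_k$, $\Lambda_k$ and $Z_k$ refer to $G'$.

**Step 2: choosing the dimension.** For such a vertex $\ell_{d'}(v)>0$. By Lemma 2.1(a) and (c), the integer $\ell_k(v)+k$ is at most $r$ and nonincreasing for $k\le d'$. So it changes at only $o(r)$ values of $k$. By averaging, there is a single $k$ with $(1-2\varepsilon)\kappa_*r\le k<d'$ for which Lemma 5.1 applies to all but $o(n)$ of these vertices. Call those vertices *good*.

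Each good $v$ has a set $Y_v\subseteq N_{G'}[v]$, of size $\ell_k(v)+k+1\ge r-o(r)$, on which every $f\in Z_k^\perp$ is linear. Partition the good vertices into *classes* according to the coefficient map $a_v:Z_k^\perp\to\mathbb R^{k+1}$.

**Step 3: some class has more than $n/2$ vertices.** Suppose not, and fix a small $\beta>0$. Let $B_0$ consist of:

- the vertices that are not good;
- the vertices $u$ with more than $\beta r$ neighbours $v$ such that $v$ is not good or $u\notin Y_v$;
- the vertices with at least $0.6r$ neighbours in a single class.

The first two sets have size $o(n)$, by counting. By (4.1), a class $W$ contributes at most $100\lambda^2|W|/r^2$ vertices to the third. So $|B_0|=o(n)$.

Starting from $B=B_0$, repeatedly add to $B$ a vertex with more than $\beta r$ neighbours in $B$. If $|B|$ reached $2|B_0|>0$, we would have $e(B,B)\ge\beta r|B|$, contrary to (4.1). So the process stops with $|B|=o(n)$. Put $U=V\setminus B$.

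The sets $Y_v\cap U$, for $v\in U$, have size at least $(1-2\beta)r\ge k+1$. Each $u\in U$ lies in $Y_v$ for at least $(1-2\beta)r$ neighbours $v\in U$, and these cannot all belong to one class. Lemma 5.2 gives
$$1-2\beta\le\frac{2(1-\varepsilon)\kappa_*}{1+\theta(1-\varepsilon)\kappa_*}+o(1).$$
The fraction is strictly smaller than $2\kappa_*/(1+\theta\kappa_*)\le1$. For small $\beta$ this is a contradiction.

**Step 4: rigidity.** Let $W$ be the large class and $Q=\bigcup_{v\in W}Y_v$. Every $f\in Z_k^\perp$ is linear on $Q$. Since $e(W,V\setminus Q)=o(nr)$, (4.1) gives $|V\setminus Q|=o(n)$. By Lemma 5.3, $\operatorname{cl}_k(G)$ has a clique on $n-o(n)$ vertices.

By (4.1), every nonempty set of $o(n)$ vertices contains a vertex with $r-o(r)\ge k$ neighbours outside the set. Absorption shows that $G$ is $k$-rigid. ∎

## 6. Bounded degree and Theorem E

Fix $d\ge2$ and $\Delta$. Call a sequence of graphs on $n\to\infty$ vertices *tree-like* if the maximum degree is at most $\Delta$ and there are $o(n)$ cycles of each fixed length.

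**Lemma 6.1.** *Let $G$ be tree-like, $W\subseteq V$ and $E'\subseteq E$. Suppose that each edge of $E'$ can be assigned to an endpoint in $W$, with at most $d$ edges assigned to each vertex. Then the submatrix of the generic rigidity matrix with rows $E'$ and the columns of $W$ has rank $|E'|-o(n)$.*

*Proof.* It suffices to prove the bound at one configuration. Colour $V$ with $1,\dots,\Delta^2+1$ so that vertices within distance two get different colours. Place the vertices of colour $c$ at $(c,c^2,\dots,c^d)$. Then any $d$ or fewer edge directions at a vertex are independent. Let $R$ be the resulting integer submatrix.

Multiply the block in row $e$ and vertex $u$ by a variable $t_{e,u}$. The matrix has full row rank when $t$ is the indicator of the assignment. Its minors have degree at most one in each variable. So it also has full row rank for some choice of signs $t_{e,u}=\pm1$. Call that matrix $\tilde R$.

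The eigenvalues of $\Sigma=RR^T$ and $\tilde\Sigma=\tilde R\tilde R^T$ lie in $[0,C]$ for some $C=C(d,\Delta)>1$. Since $\det\tilde\Sigma\ge1$, at most $|E'|\log C/\log(1/\tau)$ eigenvalues of $\tilde\Sigma$ are below any given $\tau\in(0,1)$.

For fixed $j$, the matrices $\Sigma^j$ and $\tilde\Sigma^j$ have the same diagonal entry at every edge whose $(j+1)$-neighbourhood is a tree. Indeed, a closed walk there uses each vertex–edge incidence an even number of times. Hence
$$\dim\ker\Sigma\le\operatorname{tr}(I-\Sigma/C)^j=\operatorname{tr}(I-\tilde\Sigma/C)^j+o(n)\le|E'|\Big(\frac{\log C}{\log(1/\tau)}+(1-\tau/C)^j\Big)+o(n).$$
Take $\tau$ small and then $j$ large. ∎

**Proposition 6.2.** *For fixed $\eta>0$, there is no tree-like sequence of $d$-circuits satisfying $e(U)\le(d-\eta)|U|$ for all vertex sets $U$.*

*Proof.* Suppose there is one. Fix an integer $L\ge2+\Delta^2/\eta$. Choose a set $I$ of $\Omega(n)$ vertices whose balls of radius $L$ are disjoint and induce trees. Put $X=\bigcup_{v\in I}N[v]$ and $W=V\setminus X$. Let $E'$ be the set of edges meeting $W$.

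We claim that Lemma 6.1 applies. If not, Hall's theorem gives a minimal $U\subseteq W$ with $e(U)+e(U,X)>d|U|$. By minimality, each vertex of $U$ has more than $d$ neighbours in $U\cup X$. At most one of them is in $X$, so $U$ induces a graph of minimum degree at least 2.

If $U$ has a neighbour in $N[v]$, where $v\in I$, then walking away from $v$ inside $U$ finds $L-1$ vertices of $U$ in the ball around $v$. Thus $e(U,X)\le\Delta^2|U|/(L-1)\le\eta|U|$. This contradicts $e(U)\le(d-\eta)|U|$ and proves the claim.

Let $m(X)$ be the dimension of the space of infinitesimal motions vanishing on $X$. By Lemma 6.1,
$$m(X)=d|W|-|E'|+o(n).$$
Choose a neighbour $u_v$ of each $v\in I$, and put $X'=X\setminus\{u_v:v\in I\}$. Releasing $u_v$ adds $d$ unknowns and only one equation, that of the edge $vu_v$. So
$$m(X')\ge m(X)+(d-1)|I|-o(n)>m(X).$$

Now let $q$ be a motion vanishing on $X'$. Let $\Omega\neq0$ be the stress of the circuit; it is nonzero on every edge. By Lemma 2.1(d), $\sum_u\Omega_{vu}x_0(u)q(u)=0$ for each $v\in I$. The only term that can be nonzero is the one with $u=u_v$, so $q(u_v)=0$. Hence $m(X')=m(X)$, a contradiction. ∎

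*Proof of Theorem E.* Part (a) follows by applying Proposition 6.2 to circuits in a sequence of counterexamples with girth tending to infinity.

For (b), take a sequence of such graphs with girth tending to infinity. By transitivity, $\ell_d(v)$ does not depend on $v$. Suppose that it is less than $r-d$. Choose a set $I$ of $\Omega(n)$ vertices at pairwise distance at least 3. Since $\ell_d(v)$ cannot increase on passing to a subgraph, (2.2) gives $D_d(G-I)\ge|I|$. But $G-I$ has minimum degree at least $2d$, so it has an orientation with all out-degrees at least $d$. Lemma 6.1 then gives $D_d(G-I)=o(n)$, a contradiction.

Thus $\Lambda_d(v)=\mathbb R^{N[v]}\cap P_d^\perp$. Every $f\in Z_d^\perp$ is therefore linear on each $N[v]$, with coefficient map $a_v$, say. Whether $a_v=a_w$ does not depend on the generic choice of the $x_i$, so this relation is invariant under automorphisms.

If $a_v\ne a_w$ for some edge $vw$, then every vertex lies on such an edge. Lemma 5.2 then gives $r+1<2(d+1)$, which is false. By connectivity, all the $a_v$ are equal. Now apply Lemma 5.3 with $Q=V$. ∎

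## 7. Proof of Theorem A

Suppose $np\ge c\log n$ for a constant $c>0$. With probability $1-O(n^{-2})$, the graph $G(n,p)$ has maximum degree $O(np)$ and satisfies $\|A-pJ\|=O(\sqrt{np})$; see [FO] and [LR, Theorem 5.2]. By conditioning on the number of edges, the same holds whp for $G_m$ when $m=\Omega(n\log n)$.

**Lemma 7.1.** *Fix $c>0$. If $\frac15\log n\le d\le(1-c)n$, then whp $\operatorname{cl}_d(G_{M_d})$ has a clique on $n-o(n)$ vertices.*

*Proof.* The graph $G_{M_d+1}$ has too many edges to be independent, so it contains a $d$-circuit. By Theorem 4.1, whp this circuit contains all but a $o(1)$ fraction of the edges. Given $G_{M_d+1}$, the last edge added is uniform among its edges. So whp the last edge lies in $\operatorname{cl}_d(G_{M_d})$.

Given $G_{M_d}$, the same edge is uniform among the non-edges. Hence the expected number of pairs outside $\operatorname{cl}_d(G_{M_d})$ is $o(n^2)$. Apply Markov's inequality and Corollary 3.2. ∎

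The next lemma is a routine fact about vertices of low degree.

**Lemma 7.2.** *For fixed $C$ there is $\varepsilon>0$ such that whp the following holds for all $m\le Cn\log n$. Every nonempty $B$ with $|B|\le\varepsilon n$ contains a vertex with at least $\delta(G_m)$ neighbours outside $B$.*

*Proof.* Use the standard increasing coupling $G(p)$ of the graphs $G(n,p)$. Whp $\delta=0$ for all $p\le\frac{\log n}{2n}$, and the relevant $p$ are at most $3C\frac{\log n}n$. So it suffices to treat each of $O(1)$ intervals $[p_0,p_1]$ with $np_0=\Theta(\log n)$ and $p_1-p_0=0.01\frac{\log n}n$.

Let $X_i\sim\operatorname{Bin}(n-1,p_i)$, and let $a=O(\log n)$ be least with $\Pr(X_1\le a)\ge n^{-0.99}$. For some $j\le a$, the expected number of vertices of degree $j$ in $G(p_1)$ tends to infinity. So whp $\delta(G(p_1))\le a$ [Bo, Theorem 3.1]. If $a=0$ we are done. Otherwise,
$$\Pr(X_0\le a-1)\le\Big(\frac{1-p_0}{1-p_1}\Big)^n\Pr(X_1\le a-1)\le n^{-0.97}.$$
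Also $\Pr(X_0=a-1+i)\le\Pr(X_0=a-1)(2np_0)^i/i!$. Hence $\Pr(X_0\le a+\beta\log n)\le n^{-0.9}$ for a small constant $\beta>0$.

Call a vertex *low* if its degree in $G(p_0)$ is at most $a+\beta\log n$. The expected number of paths of length one or two in $G(p_1)$ with both ends low is $O(n^{-0.8}\log^2n)$. So whp there are none.

Suppose that $B$ violates the conclusion in $G(p)$, for some $p\in[p_0,p_1]$. Every vertex of $B$ then has a neighbour in $B$, so some vertex of $B$ is not low. Each such vertex has at least $\beta\log n$ neighbours in $B$, of which at most one is low. So the non-low vertices of $B$ induce minimum degree at least $\beta\log n-1$ in $G(p_1)$. But the spectral bound shows that their average degree is at most $\varepsilon np_1+O(\sqrt{\log n})$. This is a contradiction for small $\varepsilon$. ∎

*Proof of Theorem A.* Let $m_*$ be the right side of the first assertion. Rigidity cannot occur before time $m_*$. By passing to subsequences, we may assume that one of the following cases holds.

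**Case 1: $s=n-d-1=o(n)$.** The complement $F$ of $G_{M_d}$ consists of $\binom{s+1}2$ random edges. If $s\to\infty$, the probability that $F$ has a vertex of degree at least $s/2$ is at most $n\,(O(s/n))^{s/2}=o(1)$. So whp $G_{M_d}$ is $d$-rigid by Theorem D.

If $s$ is bounded, whp $F$ is a matching. The equations $g_u^TBg_v=0$ of Section 3 then involve disjoint pairs of generic vectors. Each in turn lowers the dimension of the solution space by one. So $\sigma_d=0$, and again $G_{M_d}$ is $d$-rigid.

**Case 2: $d/\log n\to\infty$ and $d\le(1-c)n$.** The graph $G_{M_d}$ has average degree $r\ge(1+c/2)d$, and whp all its degrees are $(1+o(1))r$. By (4.1), every nonempty set of $o(n)$ vertices contains a vertex with at least $d$ neighbours outside the set. By Lemma 7.1 and absorption, whp $G_{M_d}$ is $d$-rigid.

**Case 3: $d=O(\log n)$.** Whp $\frac14n\log n\le m_*=O(n\log n)$. Put $d_1=\max\{d,\lceil\frac15\log n\rceil\}$, so that whp $M_{d_1}\le m_*$. By Lemma 7.1,
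$$\operatorname{cl}_d(G_{m_*})\supseteq\operatorname{cl}_{d_1}(G_{M_{d_1}})$$
has a clique on $n-o(n)$ vertices. By Lemma 7.2 and absorption, whp $G_{m_*}$ is $d$-rigid.

For the second assertion, let $d=\max\{k<n:M_k\le m\}$. Clearly $\operatorname{rig}(G_m)\le\min\{\delta(G_m),d\}$.

- If $m/(n\log n)\to\infty$, then $G_{M_d}\subseteq G_m$ is whp $d$-rigid by Cases 1 and 2.
- If $m\le\frac14n\log n$, then whp $\delta(G_m)=0$.
- In the remaining range, Lemma 7.1 gives a clique on $n-o(n)$ vertices in $\operatorname{cl}_d(G_m)$. Lemma 7.2 then allows absorption in dimension $\min\{\delta(G_m),d\}$. ∎

## 8. Proof of Theorem B

Take $d$ maximal with $M_d\le rn/2-2$. We may assume that $r\to\infty$ or that $r$ is constant. For constant $r$ and large $n$, we have $d=\lfloor r/2\rfloor$. For constant odd $r$, the graph $G_{n,r}$ is contiguous to the edge-disjoint union of $G_{n,r-1}$ and a random perfect matching [Wo]. So in the constant case we may assume $r=2d$.

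We first show that whp $G=G_{n,r}$ has the following properties.

1. Every $d$-circuit contains $(1-o(1))e(G)$ edges.
2. Every nonempty set of $o(n)$ vertices contains a vertex with at least $d$ neighbours outside the set.
3. For all but $o(n^2)$ non-edges $ux$, there are $\Omega(r^2)$ pairs $(v,y)\in N(u)\times N(x)$ with $v\neq y$ and $vy\notin E$.

If $r\to\infty$, then whp $G$ is an $(n,r,O(\sqrt r))$-graph; see [TY] and [KLM4, Theorem 6.1]. Property 1 is then Theorem 4.1, and properties 2 and 3 follow from (4.1).

Suppose $r=2d$ is constant. It is standard [Wo, HLW] that, for some $c'>0$, whp:

- $G$ is tree-like;
- $e(U,V\setminus U)\ge c'\min\{|U|,n-|U|\}$ for all $U$;
- $e(U)<\frac32|U|$ whenever $0<|U|\le c'n$.

The last fact gives property 2, since $2d-2\ge d$. Property 3 holds for all pairs at distance at least 4.

For property 1, a circuit has minimum degree at least 3. It therefore has at least $c'n$ vertices, and so is tree-like. Suppose it has at most $(1-\eta)dn$ edges, for a fixed $\eta>0$. Then it spans at most $(d-\eta')|U|$ edges on every set $U$, for some constant $\eta'>0$. For $|U|\ge(1-\eta/2)n$ this follows from its total size, and for smaller $U$ from edge expansion. This contradicts Proposition 6.2, so property 1 holds.

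A *switching* is a tuple $(G,u,v,x,y)$ in which $G$ is $r$-regular, the four vertices are distinct, $uv,xy\in E$ and $ux,vy\notin E$. Put $G'=G-uv-xy+ux+vy$. The map $(G,u,v,x,y)\mapsto(G',u,x,v,y)$ is an involution on switchings. So equally many switchings raise and lower $\operatorname{rk}_d$.

Let $G$ have properties 1–3. Since $e(G)\ge M_d+2$, both $G$ and every $G-uv$ contain a circuit. By property 1, all but $o(n^2r^2)$ choices of $uv$ and $xy$ have $uv$ in a circuit of $G$ and $xy$ in a circuit of $G-uv$. For these choices,
$$\operatorname{cl}_d(G-uv-xy)=\operatorname{cl}_d(G).$$
Such a switching does not lower the rank, and it raises the rank if $ux\notin\operatorname{cl}_d(G)$.

Hence the expected number of rank-lowering switchings of $G_{n,r}$ is $o(n^2r^2)$. The same is therefore true of rank-raising switchings. By property 3, whp $\operatorname{cl}_d(G)$ misses only $o(n^2)$ pairs. Corollary 3.2, property 2 and absorption show that $G$ is whp $d$-rigid. ∎
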